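\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem*{theoremu}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\Qbar}{\overline{\mathbb Q}}
\newcommand{\cur}[1]{\mathcal{#1}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Alb}{Alb}
\DeclareMathOperator{\rk}{rank}

\title{Quaternion algebras and the instability of $\C(t)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

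\begin{abstract}
We prove that the field $\C(t)$ is unstable. More precisely, we construct an existential formula in the language of rings which has both the independence property and the strict order property in $\C(t)$. The formula uses abelian fourfolds of Weil type to express that an imaginary quadratic field splits a quaternion algebra over $\Q$. We also show that every function field over an algebraically closed field of characteristic zero interprets an infinite set of prime numbers, together with all of its finite subsets.
\end{abstract}

\maketitle

\tableofcontents

\section*{Introduction}

Let $K$ be the function field of a positive dimensional variety over a field $k$. In many cases the first order theory of $K$ is known to be undecidable. This was proved for $K=\R(t)$ by Robinson in \cite{Rob64}, and Denef showed in \cite{Den78} that the existential theory of this field is already undecidable. The same was proved for $\C(t_1,t_2)$ by Kim and Roush in \cite{KR92}, and for all complex function fields of dimension at least two by Eisentr\"ager in \cite{Eis04}. Denef's argument and its descendants find a copy of $\Z$ among the rational points of a twisted elliptic curve, and then use quadratic forms over $K$ to put more structure on it. The second step is not available for $K=\C(t)$, whose Brauer group is trivial, and the decidability of $\C(t)$ is a long-standing open problem (see \cite{Poo14}, \cite{Sca25}).

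A more basic question has also been open, namely whether $\C(t)$ is stable. Recall that $K$ is \emph{unstable} if there is a definable relation $\Phi\subset K^m\times K^n$ such that for every $N$ there are $a_1,\ldots,a_N$ and $b_1,\ldots,b_N$ with $\Phi(a_j,b_l)\Leftrightarrow j\leq l$. There are two stronger conditions. The relation $\Phi$ has the \emph{independence property} if for every $N$ there are $a_1,\ldots,a_N$, and $b_\Sigma$ for $\Sigma\subset\{1,\ldots,N\}$, with $\Phi(a_j,b_\Sigma)\Leftrightarrow j\in\Sigma$. It has the \emph{strict order property} if the sets $\{b:\Phi(a,b)\}$ form arbitrarily long strictly decreasing chains.

The stable fields conjecture asserts that an infinite stable field is separably closed. This holds for superstable fields by \cite{Mac71} and \cite{CS80}, and for large fields by \cite{JTWY24}, while the recent preprint \cite{NSF26} announces a new stable field, using the geometric Lang conjecture. The field $\C(t)$ is not large, and it has been regarded as a possible counterexample. Such evidence as there was pointed towards tameness. Koll\'ar showed in \cite{Kol08} that $\C[t]$ is not existentially definable in $\C(t)$. The set of $j$-invariants of CM elliptic curves \emph{is} definable, and this had been proposed as a route to undecidability, but Scanlon proved in \cite{Sca25} that $\C$ with a predicate for this set is stable and decidable.

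We show that the situation changes once elliptic curves are replaced by abelian varieties of higher dimension. Although $\C(t)$ has no quaternion division algebras of its own, it can see those over $\Q$. A homomorphism between constant abelian varieties gives a rational point over a finite extension of $\C(t)$, so the existence of a non-zero homomorphism is a definable condition in algebraic families. Now let $A$ be an abelian surface whose endomorphism algebra is a quaternion division algebra $B$ containing $\Q(i)$, and let $E$ be an elliptic curve with complex multiplication by $F$. There are no homomorphisms between $A$ and $E$. However, we can ask whether $A\times E^2$ is isogenous to a member of one fixed family, that of fourfolds of Weil type for $\Q(i)$ with hyperbolic Hermitian form. This happens exactly when $F$ splits $B$, a condition which can be prescribed independently at each prime.

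Let $P$ denote the set of primes which do not split in $\Q(i)$, let $\mathrm{Fin}(P)$ be the set of its finite subsets, and let $\cur{F}$ be the set of imaginary quadratic fields. Our main result is as follows.

\begin{theoremu}
Let $k$ be an algebraically closed field of characteristic zero, and let $K\neq k$ be a finitely generated extension of $k$.
\begin{enumerate}
\item There is a relation, definable in the field $K$, which has the independence property and the strict order property. In particular $K$ is unstable. If $K=k(t)$, the relation is existentially definable.
\item The field $K$ interprets the three-sorted structure $(P,\mathrm{Fin}(P),\cur{F})$, with the relations `$p\in T$' and `$p$ splits in $F$'.
\end{enumerate}
\end{theoremu}

The case of interest is that of transcendence degree one, which includes both $\C(t)$ and $\Qbar(t)$.

In Section \ref{sec:def} we prove that the existence of homomorphisms is definable. For $k(t)$ this is the twisting construction of \cite{Den78}, which also underlies the definable sets of \cite{Sca25}; for other $K$ we combine it with a monodromy argument. In Section \ref{sec:weil} we prove the criterion for $F$ to split $B$. Its ingredients are classical. The link between Hermitian planes and quaternionic multiplication goes back to Shimura \cite{Shi63}, the Hermitian form of an abelian variety of Weil type is discussed in \cite{vG94}, and its behaviour in products was used by Schoen in \cite{Sch98} to study Hodge classes. In Section \ref{sec:primes} we put the two together and prove the theorem.

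We do not prove that $\C(t)$ is undecidable. What we lack is a sufficiently complicated binary relation between the primes that we interpret, and we explain in Remark \ref{rem:undec} what would be enough.

\section{Rational points and homomorphisms of abelian varieties}\label{sec:def}

Throughout, $k$ is an algebraically closed field of characteristic zero, and we fix embeddings of $\Qbar$ into $k$ and into $\C$. Varieties need not be connected. We let $K\neq k$ be a finitely generated extension, and choose a smooth, connected, projective variety $\Gamma\subset\PP^n_k$ with function field $K$. `Definable' means definable in the language of rings, with parameters from $K$.

We will use standard facts about abelian varieties freely, and refer to \cite{BL04} for them. In particular, groups of homomorphisms do not change under extensions of algebraically closed fields. Statements about them can therefore be checked over $\C$, after descending to a countable algebraically closed subfield of $k$. We write $\End^0=\End\otimes\Q$.

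\subsection{Specialisation and hyperplane sections}

We need the following theorem of Andr\'e \cite{And96}, in the form given in Theorem 1.1 of \cite{MP12}. If $\cur{Y}\rightarrow T$ is a smooth and proper morphism to an irreducible variety over an algebraically closed field of characteristic zero, then some closed fibre has the same Picard number $\rho$ as the geometric generic fibre $\cur{Y}_{\bar\eta}$.

\begin{lemma}\label{lem:spec}
Let $\cur{A},\cur{A}'$ be abelian schemes over a smooth irreducible $k$-variety $T$. Then there is a point $c\in T(k)$ at which the specialisation map
\begin{equation}
\Hom(\cur{A}_{\bar\eta},\cur{A}'_{\bar\eta})\otimes\Q\rightarrow\Hom(\cur{A}_c,\cur{A}'_c)\otimes\Q
\end{equation}
is an isomorphism.
\end{lemma}

\begin{proof}
The map is always injective. For abelian varieties $A,A'$ we have
\begin{equation}
\rho(A\times A')=\rho(A)+\rho(A')+\rk\Hom(A,A'),
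\end{equation}
and none of the terms on the right can decrease under specialisation. So it suffices to apply Andr\'e's theorem to $\cur{A}\times_T\cur{A}'$.
\end{proof}

The next lemma is not needed when $K=k(t)$.

\begin{lemma}\label{lem:lef}
Let $Y\subset\PP^N_k$ be smooth, connected and projective of dimension at least $2$, and let $X$ be an abelian variety over $k$.
\begin{enumerate}
\item Every smooth hyperplane section $D\subset Y$ is connected, and a morphism $Y\rightarrow X$ which is constant on $D$ is constant.
\item There is a smooth hyperplane section $D\subset Y$ such that every morphism $D\rightarrow X$ extends to $Y$.
\end{enumerate}
\end{lemma}

\begin{proof}
By the Lefschetz hyperplane theorem, $D$ is connected and $\Alb(D)\rightarrow\Alb(Y)$ is surjective with connected kernel $N_D$. Moreover $N_D=0$ if $\dim Y\geq3$. This proves (1), and reduces (2) to finding $D$ with $\Hom(N_D,X)=0$ when $Y$ is a surface.

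Let $T$ be the variety of smooth hyperplane sections of $Y$. We first claim that every homomorphism $\alpha:\Alb(D_{\bar\eta})\rightarrow X_{\bar\eta}$ kills $N_{D_{\bar\eta}}$. To see this we may take $k=\C$. Since $\alpha$ is defined over a finite \'etale cover of a dense open subset of $T$, every class $v\in\alpha^*H^1(X,\Q)\subset H^1(D,\Q)$ is fixed by a subgroup of finite index in the monodromy group. Let $\delta$ be a vanishing cycle of a Lefschetz pencil. Some positive power
\begin{equation}
v\mapsto v\pm r\langle v,\delta\rangle\delta
\end{equation}
of its Picard--Lefschetz transformation fixes $v$, so $\langle v,\delta\rangle=0$. The orthogonal complement of the vanishing cycles is $H^1(Y,\Q)$ (see \S2.3 and \S3.2 of \cite{Voi03}). Hence $v\in H^1(Y,\Q)$, and the claim follows.

Now apply Lemma \ref{lem:spec} to the relative Jacobian over $T$ and the constant abelian scheme $X\times T$. We obtain a smooth hyperplane section $D$ over $k$ with
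\begin{equation}
\rk\Hom(\Alb(D),X)=\rk\Hom(\Alb(Y),X).
\end{equation}
Since $\Alb(D)$ is isogenous to $\Alb(Y)\times N_D$, we get $\Hom(N_D,X)=0$.
\end{proof}

\subsection{Definability}

We begin with a well known fact.

\begin{lemma}\label{lem:const}
The subfield $k$ is existentially definable in $K$.
\end{lemma}

\begin{proof}
Choose a squarefree $g\in\Q[x]$ such that the curve $y^2=g(x)$ has genus greater than $h^0(\Gamma,\Omega^1_\Gamma)$. A dominant rational map from $\Gamma$ to this curve would be injective on regular $1$-forms, so there is none. Hence $k=\{x\in K:\exists y\in K,\ y^2=g(x)\}$.
\end{proof}

For $d\in\{3,5\}$, let $U_d$ be the variety of monic squarefree polynomials of degree $d$. For $f\in U_d(k)$, let $C_f$ be the smooth projective model of $y^2=f(x)$, and let $J_f$ be its Jacobian. The functions $1,x,\ldots,x^{(d-1)/2},y$ embed the $C_f$ in projective space as an algebraic family of curves of degree $d$. Every elliptic curve over $k$ is isomorphic to some $J_e$ with $e\in U_3(k)$. Every simple abelian surface is isogenous to a principally polarised one, and hence to some $J_f$ with $f\in U_5(k)$.

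If $S$ is an affine $k$-variety, we use coordinates to regard $S(k)$ as a set of tuples of elements of $K$. By Lemma \ref{lem:const} it is existentially definable.

\begin{proposition}\label{prop:def}
Let $\cur{X}\subset\PP^N\times S$ be a projective abelian scheme over an affine $k$-variety $S$. Then the set
\begin{equation}
\left\{(f,s)\in U_d(k)\times S(k):\Hom(J_f,\cur{X}_s)\neq0\right\}
\end{equation}
is definable in $K$. If $K=k(t)$, it is existentially definable.
\end{proposition}

\begin{proof}
Write $X=\cur{X}_s$. The condition says that there is a non-constant morphism $C_f\rightarrow X$. Recall that every rational map from a smooth variety to $X$ is a morphism.

Suppose first that $K=k(t)$, and let $L=K(\sqrt{f(t)})$, which is the function field of $C_f$. Since $X(K)=X(k)$, the condition is that $X(L)\neq X(K)$. This says that there are $u_j,v_j\in K$ such that the elements $u_j+v_j\sqrt{f(t)}$ satisfy the equations of $\cur{X}_s$, with $(u_j,v_j)=(1,0)$ for some $j$ and $v_l\neq0$ for some $l$. Expanding the equations in the basis $1,\sqrt{f(t)}$ gives an existential formula in $f$ and $s$.

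In general, let $Y=\Gamma\times C_f$, with the Segre embedding. If $(b_0:\cdots:b_n)\in\Gamma(K)$ is the generic point, then the hyperplane section $D\subset Y$ with coefficients $c=(c_{jl})$ has generic fibre
\begin{equation}
Z_{f,c}=C_{f,K}\cap\Big\{\sum_{j,l}c_{jl}b_jx_l=0\Big\}
\end{equation}
over $\Gamma$. This is non-empty. If $D$ is smooth, then it is integral and has the same dimension as $\Gamma$. So $Z_{f,c}=\mathrm{Spec}\,k(D)$ and $[k(D):K]=d$. We claim that
\begin{equation}\label{eq:crit}
\Hom(J_f,X)\neq0\iff X(k(D))\neq X(K)\text{ for every smooth hyperplane section }D.
\end{equation}

Let $\alpha:C_f\rightarrow X$ be non-constant. Suppose that $\alpha\circ\mathrm{pr}_2$ agrees on $D$ with $\beta\circ\mathrm{pr}_1$ for some $\beta:\Gamma\rightarrow X$. Then their difference is constant on $Y$ by Lemma \ref{lem:lef}(1), which forces $\alpha$ to be constant. So $\alpha\circ\mathrm{pr}_2$ gives a point of $X(k(D))$ outside $X(K)$. Conversely, if $\Hom(J_f,X)=0$, then every morphism $Y\rightarrow X$ factors through $\Gamma$. Hence $X(k(D))=X(K)$ for the section $D$ given by Lemma \ref{lem:lef}(2). This proves (\ref{eq:crit}).

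It remains to express the right hand side of (\ref{eq:crit}) by a formula. The pairs $(f,c)$ over $k$ which give a smooth hyperplane section form a constructible set, which is definable by Lemma \ref{lem:const}. For each such $c$ we require that there is a field extension $L/K$ of degree $d$ with $Z_{f,c}(L)\neq\emptyset$ and $\cur{X}_s(L)\neq\cur{X}_s(K)$; the first of these conditions forces $L\cong k(D)$. This is a first order statement. Indeed, $L$ can be presented as $K[z]/(m)$ with $m$ monic and irreducible of degree $d$, and its elements are then $d$-tuples of elements of $K$.
\end{proof}

\section{Fourfolds of Weil type and quaternion algebras}\label{sec:weil}

Until \S\ref{sec:family} we work over $\C$. For an abelian variety $X$ we write $V_X=H_1(X,\Q)$, and we let $I$ denote the complex structure on $V_X\otimes\R$. Thus $\End^0(X)$ consists of the endomorphisms of $V_X$ which commute with $I$. By a polarisation we mean an alternating form $\psi:V_X\times V_X\rightarrow\Q$ with $\psi(Ix,Iy)=\psi(x,y)$, and $\psi(Ix,x)>0$ for $x\neq0$.

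\begin{definition}
A \emph{Gaussian structure} on $X$ consists of an element $\iota\in\End^0(X)$ with $\iota^2=-1$, and a polarisation $\psi$ with $\psi(\iota x,\iota y)=\psi(x,y)$. Letting $i$ act as $\iota$ makes $V_X$ into a $\Q(i)$-vector space, and
\begin{equation}\label{eq:herm}
h(x,y)=\psi(\iota x,y)+i\psi(x,y)
\end{equation}
is a non-degenerate Hermitian form on it, linear in $x$. The structure is \emph{split} if $h$ is hyperbolic, that is, if it has a totally isotropic subspace of half the dimension.
\end{definition}

These notions depend only on the isogeny class of $X$. Any $\iota$ with $\iota^2=-1$ is part of a Gaussian structure, since an arbitrary polarisation $\psi$ can be replaced by $\psi+\iota^*\psi$.

\subsection{Hermitian planes}

Let $(W,h)$ be a non-degenerate Hermitian plane over $\Q(i)$. We write $\iota$ for multiplication by $i$ and $\psi=\mathrm{Im}\,h$, so that (\ref{eq:herm}) holds. We always regard $W_\R=W\otimes_\Q\R$ as a complex vector space by means of $\iota$, and determinants and eigenvalues refer to this structure.

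Choose a non-zero $\Q(i)$-bilinear alternating form $\delta$ on $W$. Define an antilinear map $\theta:W\rightarrow W$ by $h(x,y)=\delta(x,\theta y)$, and set
\begin{equation}
B(W,h)=\Q(i)\oplus\Q(i)\theta\subset\End_\Q(W).
\end{equation}
This does not depend on $\delta$, and $B(W,-h)=B(W,h)$.

\begin{lemma}\label{lem:plane}
\begin{enumerate}
\item If $h=\mathrm{diag}(a_1,a_2)$, then $B(W,h)$ is the quaternion algebra $(-1,-a_1a_2)_\Q$. It is indefinite if and only if $h$ is.
\item If $g\in\End_\R(W_\R)$ commutes with $B(W,h)$, then $h(gx,gy)=\det(g)h(x,y)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $e_1,e_2$ be the given orthogonal basis, and normalise $\delta$ by $\delta(e_1,e_2)=1$. Then $\theta e_1=a_1e_2$ and $\theta e_2=-a_2e_1$. So $\theta^2=-a_1a_2$ and $\theta\iota=-\iota\theta$, which gives (1). For (2), we have $h(gx,gy)=\delta(gx,g\theta y)=\det(g)\delta(x,\theta y)$.
\end{proof}

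\begin{lemma}\label{lem:surf}
Let $A$ be an abelian surface with a Gaussian structure. If $h$ is definite, then $A$ is not simple. If $h$ is indefinite, then $B(V_A,h)\subset\End^0(A)$.
\end{lemma}

\begin{proof}
The complex structure $I$ commutes with $\iota$ and preserves $h$. So $V_A\otimes\R$ is the $h$-orthogonal sum of the subspaces $W_\pm$ on which $I=\pm\iota$. On $W_\pm$ we have $h(x,x)=\pm\psi(Ix,x)$, so $h$ is positive definite on $W_+$ and negative definite on $W_-$.

If $h$ is definite, then $I=\pm\iota$, and every $\Q(i)$-line in $V_A$ defines an elliptic curve in $A$. If $h$ is indefinite, then $I$ has eigenvalues $i$ and $-i$. Hence it preserves $\delta$ as well as $h$, and so commutes with $\theta$.
\end{proof}

There is also a converse.

\begin{lemma}\label{lem:pol}
Suppose that $(W,h)$ is indefinite, and let $I$ be a complex structure on $W_\R$ which commutes with $B(W,h)$. Then one of $\pm\psi$ is a polarisation for $I$.
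\end{lemma}

\begin{proof}
Since $I$ commutes with $\theta$ and $\iota$ does not, $I\neq\pm\iota$. Hence the subspaces $W_\pm$ on which $I=\pm\iota$ are both complex lines, and $\det I=1$. By Lemma \ref{lem:plane}(2), $I$ preserves $h$, and hence $\psi$. It follows that $W_+$ and $W_-$ are $h$-orthogonal, so $h$ has opposite signs on them. They are also orthogonal for the symmetric form $\psi(Ix,y)$, and $\psi(Ix,x)=\pm h(x,x)$ on $W_\pm$. So this form is definite.
\end{proof}

Let $B'$ denote the commutant of $B(W,h)$ in $\End_\Q(W)$. It is isomorphic to the opposite algebra of $B(W,h)$. Since $W$ is a two-dimensional representation of $B'$ over $\Q(i)$, the restriction of $\det$ to $B'$ is the reduced norm. In particular, if $h$ is indefinite, then $\det$ takes rational values of both signs on $B'$.

\subsection{The splitting criterion}

\begin{theorem}\label{thm:crit}
Let $A$ be a simple complex abelian surface, and $E$ a complex elliptic curve. The following are equivalent.
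\begin{enumerate}
\item There is an abelian fourfold $X$, admitting a split Gaussian structure, with $\Hom(A,X)\neq0$ and $\Hom(E,X)\neq0$.
\item The algebra $B=\End^0(A)$ is an indefinite quaternion algebra over $\Q$, the field $F=\End^0(E)$ is imaginary quadratic, and both $\Q(i)$ and $F$ split $B$.
\end{enumerate}
\end{theorem}

\begin{proof}
Assume (1). Up to isogeny, $X=A\times Y$ with $Y=E\times E'$ for some elliptic curve $E'$. There are no non-zero homomorphisms between $A$ and $Y$, so $\iota$ and $\psi$ are both block diagonal. Thus $A$ and $Y$ inherit Gaussian structures, and $(V_A,h_A)\perp(V_Y,h_Y)$ is hyperbolic. So is $(V_A,h_A)\perp(V_A,-h_A)$. Witt's cancellation theorem for Hermitian forms (Chapter 7, \S9 of \cite{Sch85}) therefore gives
\begin{equation}
(V_Y,h_Y)\cong(V_A,-h_A).
\end{equation}
As $A$ is simple, Lemma \ref{lem:surf} shows that $h_A$ is indefinite, and hence so is $h_Y$. By the same lemma, the indefinite quaternion algebra $B(V_A,h_A)\cong B(V_Y,h_Y)$ embeds in both $\End^0(A)$ and $\End^0(Y)$.

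Now $B=\End^0(A)$ is a division algebra acting on a $\Q$-vector space of dimension $4$, so it must equal $B(V_A,h_A)$. It contains $\Q(i)$, and is therefore split by $\Q(i)$. Since $\End^0(Y)$ is not commutative, $E'$ is isogenous to $E$, and $\End^0(Y)=M_2(F)$. The resulting map $B\otimes F\rightarrow M_2(F)$ is an isomorphism, because its source is simple and the dimensions agree. So $F$ splits $B$, and in particular $F\neq\Q$. This proves (2).

Now assume (2). Since $\Q(i)$ splits $B$, there is an element $\iota\in B$ with $\iota^2=-1$. Extend it to a Gaussian structure $(\iota,\psi)$ on $A$, and write $W=V_A$. By Lemma \ref{lem:surf}, $h$ is indefinite and $B=B(W,h)$.

Since $F$ splits $B$, we can embed $B$ in $M_2(F)=\End^0(E^2)$. Then $V_{E^2}$ and $W$ are both one-dimensional over the division algebra $B$, and we identify them as $B$-modules. The complex structure of $E^2$ commutes with $B$, so by Lemma \ref{lem:pol} there is a sign $\varepsilon$ such that $\varepsilon\psi$ is a polarisation of $E^2$. Choose $g\in B'$ with $\varepsilon\det(g)<0$. Then
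\begin{equation}
\left(\iota\oplus\iota,\ \psi\oplus(-\det(g))\psi\right)
\end{equation}
is a Gaussian structure on $X=A\times E^2$. By Lemma \ref{lem:plane}(2), the $\Q(i)$-plane $\{(gx,x):x\in W\}$ is totally isotropic. So the structure is split, which proves (1).
\end{proof}

\subsection{An algebraic family, and other ground fields}\label{sec:family}

To use Theorem \ref{thm:crit} inside a formula, we need the fourfolds in question to be isogenous to the members of a single family of finite type, independent of $B$ and $F$.

\begin{lemma}\label{lem:family}
There is a projective abelian scheme $\cur{W}$ over an affine $\Qbar$-variety $S$, of relative dimension $4$, with the following property. A complex abelian fourfold admits a split Gaussian structure if and only if it is isogenous to $\cur{W}_s$ for some $s\in S(\C)$.
\end{lemma}

\begin{proof}
Let $M$ be the fine moduli scheme over $\Qbar$ of principally polarised abelian fourfolds with a full level structure of some fixed, sufficiently large level (Theorem 7.9 of \cite{MFK94}). The automorphism scheme of the universal polarised abelian scheme is finite over $M$; here automorphisms are not required to preserve the level structure. Let $M'$ be the reduced closed subscheme of those automorphisms $\iota$ with $\iota^2=-1$.

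Each complex point of $M'$ gives a fourfold with a Gaussian structure. The spaces $(V,h)$ form a local system on $M'(\C)$, so their isometry class is constant on each connected component. Take the union of the components of $M'$ on which $h$ is hyperbolic, and let $S$ be the disjoint union of finitely many affine open sets covering it. Let $\cur{W}$ be the pull-back of the universal abelian scheme. Every complex fibre of $\cur{W}$ then admits a split Gaussian structure.

Conversely, suppose that $X$ has a split Gaussian structure. Choose a $\Q(i)$-basis $e_1,e_2,e_1',e_2'$ of $V_X$ with
\begin{equation}
h(e_j,e_l)=h(e_j',e_l')=0,\qquad h(e_j,e_l')=\begin{cases}1&j=l\\0&j\neq l.\end{cases}
\end{equation}
Its $\Z[i]$-span is an $\iota$-stable lattice on which $\psi=\mathrm{Im}\,h$ is integral and unimodular. This lattice defines a principally polarised fourfold, isogenous to $X$, of which $\iota$ is an automorphism. After choosing a level structure, it is a fibre of $\cur{W}$.
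\end{proof}

\begin{corollary}\label{cor:crit}
Let $A$ be a simple abelian surface and $E$ an elliptic curve over $k$. Then there exists $s\in S(k)$ with $\Hom(A,\cur{W}_s)\neq0$ and $\Hom(E,\cur{W}_s)\neq0$ if and only if condition (2) of Theorem \ref{thm:crit} holds.
\end{corollary}

\begin{proof}
For $k=\C$ this follows from Theorem \ref{thm:crit} and Lemma \ref{lem:family}. In general, $A$ and $E$ are defined over a countable algebraically closed subfield of $k$, which embeds in $\C$ over $\Qbar$. So it suffices to show that both conditions are unchanged by an extension $k\subset k'$ of algebraically closed fields.

This is clear for (2). For the other condition, a point $s\in S(k')$ and two non-zero homomorphisms to $\cur{W}_s$ are defined over a finitely generated $k$-subalgebra of $k'$. Specialise at any $k$-point of this algebra. The homomorphisms remain non-zero by rigidity.
\end{proof}

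We now recall the classification of quaternion algebras over $\Q$ (Chapter 14 of \cite{Voi21}). Taking the set of ramified primes gives a bijection between indefinite quaternion division algebras and non-empty finite sets of primes of even cardinality. We write $B_R$ for the algebra ramified at $R$. A quadratic field $F$ splits $B_R$ if and only if no prime of $R$ splits in $F$. Thus the algebras occurring in Theorem \ref{thm:crit} are among the $B_R$ with $R$ in
\begin{equation}
\cur{E}=\left\{R\in\mathrm{Fin}(P):R\neq\emptyset,\ \#R\text{ is even}\right\},
\end{equation}
where $P$ consists of $2$ and the primes congruent to $3$ modulo $4$.

\begin{lemma}\label{lem:exist}
For every $R\in\cur{E}$ there exists $f\in U_5(\Qbar)$ such that $J_f$ is simple and $\End^0(J_f)\cong B_R$.
\end{lemma}

\begin{proof}
We can write $B_R=(-1,a)_\Q$ with $a>0$. So $B_R=B(W,h)$ for $h=\mathrm{diag}(1,-a)$. There are uncountably many square roots $I$ of $-1$ in $B'\otimes\R\cong M_2(\R)$. By Lemma \ref{lem:pol}, each defines an isogeny class of complex abelian surfaces with $B_R\subset\End^0$.

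Let $u\in\End_\Q(W)$ be outside $B_R$. By the double centraliser theorem, the elements of $B'$ commuting with $u$ form a proper subalgebra. Since $B'$ is a division algebra, this is a field of degree at most $2$. Hence $u$ commutes with at most two of the $I$. As there are only countably many $u$, some $I$ gives a complex abelian surface with $\End^0=B_R$.

Spread this surface out over a smooth irreducible $\Qbar$-variety. Lemma \ref{lem:spec} then gives an abelian surface over $\Qbar$ with $\End^0\cong B_R$. It is simple because $B_R$ is a division algebra, so it is isogenous to some $J_f$.
\end{proof}

\section{Prime numbers inside function fields}\label{sec:primes}

\begin{definition}
For $f\in U_5(k)$ and $e\in U_3(k)$, let $\Phi(f,e)$ be the statement
\begin{equation}
\exists s\in S(k):\quad\Hom(J_f,\cur{W}_s)\neq0\ \text{ and }\ \Hom(J_e,\cur{W}_s)\neq0.
\end{equation}
We regard $\Phi$ as a subset of $K^5\times K^3$.
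\end{definition}

By Proposition \ref{prop:def}, $\Phi$ is definable in $K$, and it is existentially definable if $K=k(t)$. Suppose that $\End^0(J_f)\cong B_R$ with $R\in\cur{E}$. Then Corollary \ref{cor:crit} says that
\begin{equation}\label{eq:main}
\Phi(f,e)\iff\End^0(J_e)\in\cur{F}\text{ and no prime of }R\text{ splits in }\End^0(J_e).
\end{equation}

\subsection{Instability}

\begin{lemma}\label{lem:approx}
Let $T,T'$ be disjoint finite sets of primes. Then there exists $e\in U_3(\Qbar)$ such that $J_e$ has complex multiplication by a field in which no prime of $T$ splits and every prime of $T'$ splits.
\end{lemma}

\begin{proof}
By weak approximation there is a negative rational number $a$ which is a non-square in $\Q_p$ for $p\in T$ and a square in $\Q_p$ for $p\in T'$. Take an elliptic curve with complex multiplication by $\Q(\sqrt{a})$.
\end{proof}

\begin{theorem}\label{thm:unstable}
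The relation $\Phi$ has the independence property and the strict order property. In particular, $K$ is unstable.
\end{theorem}

\begin{proof}
Choose pairwise disjoint sets $R_1,\ldots,R_N\in\cur{E}$, and corresponding polynomials $f_1,\ldots,f_N$ as in Lemma \ref{lem:exist}. For $\Sigma\subset\{1,\ldots,N\}$, let $e_\Sigma$ be given by Lemma \ref{lem:approx} with $T=\bigcup_{j\in\Sigma}R_j$ and $T'=\bigcup_{j\notin\Sigma}R_j$. By (\ref{eq:main}), $\Phi(f_j,e_\Sigma)$ holds if and only if $j\in\Sigma$. This is the independence property, and taking $\Sigma=\{1,\ldots,l\}$ shows that $K$ is unstable.

Next choose a chain $R_1\subsetneq R_2\subsetneq\cdots$ in $\cur{E}$, with corresponding polynomials $f_j$. By (\ref{eq:main}) the sets $\{e:\Phi(f_j,e)\}$ decrease. Lemma \ref{lem:approx}, with $T=R_j$ and $T'=R_{j+1}\setminus R_j$, shows that they decrease strictly.
\end{proof}

\subsection{Finite sets of primes}

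Recall that to interpret a structure in $K$ is to give a surjection from a definable set onto each of its sorts, such that equality and the given relations pull back to definable relations.

\begin{theorem}\label{thm:interp}
The field $K$ interprets $(P,\mathrm{Fin}(P),\cur{F})$, with the relations `$p\in T$' and `$p$ splits in $F$'.
\end{theorem}

\begin{proof}
We first interpret the partially ordered set $(\cur{E},\subset)$. The surface $J_f$ is simple if and only if $\Hom(J_f,J_e)=0$ for all $e\in U_3(k)$. This is a definable condition, by Proposition \ref{prop:def} applied to the family of elliptic curves over $U_3$. So
\begin{equation}
\cur{Q}=\left\{f\in U_5(k):J_f\text{ is simple and }\exists e\ \Phi(f,e)\right\}
\end{equation}
is definable. By Corollary \ref{cor:crit} and Lemma \ref{lem:approx}, it consists exactly of those $f$ with $\End^0(J_f)\cong B_{R(f)}$ for some $R(f)\in\cur{E}$. The map $f\mapsto R(f)$ is onto $\cur{E}$ by Lemma \ref{lem:exist}. For $f,f'\in\cur{Q}$, it follows from (\ref{eq:main}) and Lemma \ref{lem:approx} that
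\begin{equation}
R(f)\subset R(f')\iff\forall e\ \big(\Phi(f',e)\Rightarrow\Phi(f,e)\big).
\end{equation}
This gives the interpretation of $(\cur{E},\subset)$.

We next recover $P$ from $(\cur{E},\subset)$. Call the minimal elements of $\cur{E}$ atoms; they are the two-element subsets of $P$. Two distinct atoms meet if and only if they have no least upper bound in $\cur{E}$. Indeed, if they are disjoint then their union is a least upper bound. If they meet, then their union has three elements, and adjoining any further prime of $P$ gives a minimal upper bound. So we can represent $p\in P$ by any pair of distinct atoms $R=\{p,a\}$, $R'=\{p,b\}$, and the set of such pairs is definable.

The atom $\{a,b\}$ is definable from $R$ and $R'$, since it is the only other atom which lies below all of their upper bounds. An atom contains $p$ if and only if it meets both $R$ and $R'$ and is different from $\{a,b\}$. An arbitrary $T\in\cur{E}$ contains $p$ if and only if some atom below $T$ does. Thus membership is definable. So is equality of primes, as two primes are equal if and only if they belong to the same elements of $\cur{E}$. Every finite subset of $P$ is the intersection of two elements of $\cur{E}$, so we also obtain $\mathrm{Fin}(P)$ with its membership relation.

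Finally, let $F\in\cur{F}$. Infinitely many primes of $P$ are non-split in $F$, by Chebotarev's theorem applied to complex conjugation in $F(i)$. Hence by (\ref{eq:main}), $J_e$ has complex multiplication if and only if $\Phi(f,e)$ holds for some $f\in\cur{Q}$. The map $e\mapsto\End^0(J_e)$ takes this definable set onto $\cur{F}$, and $e,e'$ have the same image if and only if $\Hom(J_e,J_{e'})\neq0$. For the same reason, $p\in P$ is non-split in $\End^0(J_e)$ if and only if there exists $f\in\cur{Q}$ with $p\in R(f)$ and $\Phi(f,e)$.
\end{proof}

Theorems \ref{thm:unstable} and \ref{thm:interp} together give the theorem of the introduction. The first shows that the theory of $K$ is neither NIP nor simple, and the second also excludes the common generalisation NTP$_2$ of these two conditions.

\begin{corollary}
The theory of $K$ has the tree property of the second kind.
\end{corollary}

\begin{proof}
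Choose distinct primes $p_{jl}\in P$ for $1\leq j,l\leq N$, and let $T_j=\{p_{j1},\ldots,p_{jN}\}$. Consider the conditions $T\cap T_j=\{p_{jl}\}$ on $T\in\mathrm{Fin}(P)$, which are instances of a single formula. For fixed $j$ they are pairwise inconsistent, while any choice of one condition for each $j$ is consistent. As $N$ is arbitrary, the result follows by compactness.
\end{proof}

\begin{remark}\label{rem:undec}
To deduce that the theory of $K$, with finitely many parameters, is undecidable, it would be enough to define the map $P\rightarrow\cur{F}$ given by $p\mapsto\Q(\sqrt{-p})$. Two sets $T,T'\in\mathrm{Fin}(P)$ would then define a bipartite graph, in which $p\in T$ is joined to $q\in T'$ when $q$ splits in $\Q(\sqrt{-p})$. By Dirichlet's theorem every finite bipartite graph arises in this way, and the theory of finite bipartite graphs is undecidable \cite{Nie96}. We do not know whether this map is definable. The relation (\ref{eq:main}) treats inert and ramified primes alike, so a further idea would be needed.
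\end{remark}

\end{document}
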